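\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\UU}{{\cal U}}
\newcommand{\EE}{{\cal E}}
\newcommand{\PP}{{\cal P}}
\newcommand{\MM}{{\cal M}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\rank}{\mathop{\rm rank}}
\newcommand{\head}[1]{\vspace{4mm}\noindent{\bf #1.}\ }
\newcommand{\cl}[1]{\vspace{4mm}\noindent{\em Claim #1.}\ }
\newcommand{\pf}{\vspace{3mm}\noindent{\bf Proof.}\ }
\newcommand{\pfcl}{\vspace{3mm}\noindent{\em Proof.}\ }
\newcommand{\bx}{\hspace*{\fill}$\blacksquare$\par\vspace{4mm}}
\newcommand{\obx}{\hspace*{\fill}$\Box$\par\vspace{4mm}}
\begin{document}

\begin{center}
{\LARGE\bf Tensor subalgebras and an effective\\[2mm] First Fundamental Theorem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\small{\bf Abstract.}
Let $S$ be a $*$-closed set of tensors of bounded order over $\C^n$, and let $G$ be its stabilizer in the unitary group. By a theorem of Schrijver, the $G$-invariant tensors are spanned by the tensor networks built from $S$. We show that, for invariants of any fixed order, networks with $2^{O(n\log^3n)}$ vertices suffice. Hence polynomial invariants of degree $2^{O(n\log^3n)}$ separate the unitary orbits of tuples of tensors. The general degree bounds give $2^{O(n^2)}$, and degree $2^{n-1}$ is necessary. We also show that unitary, orthogonal and local unitary equivalence of tensors can be decided in time $2^{O(n\log^3n)}$ times a polynomial in the input size. Both results come from a structure theorem: after $O(\log n)$ generic vectors are added to $S$, the algebra of invariants is generated by vectors and matrices that are values of small trees.

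}

\section{Introduction}

Let $V=\C^n$ with $n\geq 2$, and let $S$ be a set of mixed tensors over $V$ with $S=S^*$. Put
\begin{equation}
G:=\UU(n)^S=\{U\in\UU(n)\mid x^U=x\text{ for all }x\in S\}.
\end{equation}
Schrijver [15] proved that every $G$-invariant tensor can be obtained from $S$ and the identity matrix by tensor products, contractions and linear combinations. In other words, the invariants are spanned by the {\em networks} over $S$ (defined in Section 2). This is a First Fundamental Theorem for every compact linear group. Derksen and Makam [7] extended it to reductive groups. It also determines the ranks of connection matrices of real edge-colouring models (Regts [13]).

The theorem does not say how large the networks have to be. The answer governs the degree of the invariants needed to classify tensors under $\UU(n)$. For matrices, networks of polynomial size suffice (Pearcy [12]). For tensors of a fixed order $d\geq3$, the general bound of Derksen [5] gives degree $2^{O(n^2)}$, apart from a factor polynomial in the number of tensors. Its exponent is the dimension of the group. The known lower bounds for tensor actions have the form $2^{\Omega(n)}$, where the exponent is the rank of the group; see [6], and [1] for both bounds in the setting of tensor networks. (A bound with linear exponent is stated in [17]. It is derived there from [5], where however the exponent is quadratic, and we do not use it.)

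In this paper we close this gap for the unitary group, up to logarithmic factors in the exponent. Let the tensors in $S$ have order at most $d$, with $d$ fixed. We prove:
\begin{equation}
\parbox{11cm}{the $G$-invariant tensors of order $q$ are spanned by the networks over $S$ with at most $(q+2)^{O(n\log^3n)}$ vertices}
\end{equation}
(Theorem 2). The bound does not depend on the number of tensors. It implies that invariants of degree $2^{O(n\log^3n)}$ separate unitary orbits, whereas degree $2^{n-1}$ can be necessary (Section 5).

In Section 6 we give a deterministic algorithm that decides unitary equivalence of tensors in time $2^{O(n\log^3n)}$ times a polynomial in the input size. The problem is at least as hard as graph isomorphism; for its complexity see [3] and [11]. Solving for the entries of a unitary matrix takes time $2^{O(n^2)}$, and we know of no earlier worst-case bound with a smaller exponent. For the analogous problem for the general linear group over a finite field, Sun [16] was the first to get below the exponent $n^2$, and [9] reaches about $n^{3/2}$.

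Both results rest on Theorem 1. It says that $O(\log n)$ generic vectors reduce any set of tensors of bounded order to vectors and matrices, which are given by polynomials of degree $2^{O(\log^2n)}$ in these vectors. So the $n^2$ unknown entries of a unitary matrix can be replaced by $O(n\log n)$ unknowns.

Fixing a few points and then refining is the method of Babai [2] for permutation groups. A linear version was introduced by Li and Qiao [10] and is used in [9] and [16]. We also use an argument of Flanders [8] on spaces of matrices of bounded rank. The passage from order 3 to higher order by differentiation is in the spirit of Cohen and Moshkovitz [4]. The main new step is Claim 1 in Section 3. It forces the refinement to shrink dimensions by a constant factor.

\section{Preliminaries}

Throughout, $d\geq 3$ is fixed, and constants in $O(\cdot)$ depend on $d$ only.

Put $W:=V\oplus V^*$. Let $(\cdot,\cdot)$ be the symmetric bilinear form on $W$ that pairs $V$ with $V^*$ and vanishes on each of them. Let $a\mapsto a^*$ be the conjugate-linear map that interchanges $e_i$ and $e_i^*$, and put $\langle a,b\rangle:=(a,b^*)$. The group $\UU(n)$ acts on $W$ and preserves all of this. These structures extend factorwise to $T_q:=W^{\otimes q}$. By a {\em tensor of order $q$} we mean an element of one of the $2^q$ summands of $T_q$ in which each factor is $V$ or $V^*$. The summand is its {\em type}. Using $(\cdot,\cdot)$, we view elements of $T_q$ as $q$-linear forms on $W$, and elements of $T_2$ also as operators on $W$. Put $I:=\sum_ie_i\otimes e_i^*$.

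Let $S=S^*$ be a set of tensors of positive order. A {\em network over $S$} is a finite graph in which each vertex carries some $x\in S$ and has one half-edge for each factor of $x$. An edge joins a half-edge of type $V$ to one of type $V^*$. The remaining half-edges are the {\em legs}, and they are linearly ordered. We allow vertexless edges, with value $I$, and vertexless loops, with value $n$. The {\em value} of a network is obtained by taking the tensor product over the vertices and contracting along the edges. We mostly identify a network with its value. Its {\em size} is its number of vertices, and it is {\em closed} if it has no legs. The theorem of Schrijver [15] reads:
\begin{equation}\label{sch}
\parbox{11cm}{if $G=\UU(n)^S$, then $T_q^G$ is spanned by the networks over $S$ with $q$ legs.}
\end{equation}

A {\em tree} is a connected network that has no cycle and has at least one leg. So $I$ is a tree of size 0. A {\em $D$-forest} is a network each of whose components is a tree with one or two legs and of size at most $D$. The following is immediate:
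\begin{equation}\label{con}
\parbox{11cm}{a contraction of a $D$-forest is the product of a $D$-forest with either a tree with at most two legs and size at most $2D$, or the inner product of two trees with at most two legs and size at most $D$.}
\end{equation}

For $z=(z_1,\ldots,z_m)\in V^m$ put
\begin{equation}
S(z):=S\cup\{z_1,\ldots,z_m,z_1^*,\ldots,z_m^*\},\qquad G_z:=\UU(n)^{S(z)}.
\end{equation}
A network over $S(z)$ is a polynomial function of the $2mn$ real coordinates of $z$, of degree at most its size. We identify $V^{2k}$ with $W^k$ by means of the vectors $z_{2j-1}+z_{2j}^*$.

Consider trees with two legs as operators on $W$. A product of two such trees is such a tree or 0, and sizes add. The adjoint $M^\dagger$ and the transpose $M^{\sf T}$ of such a tree $M$ are trees of the same size. The identity of $W$ is the sum of $I$ and its transpose. Since $\dim{\rm End}(W)=4n^2$, the algebra generated by a set of operators is spanned by products of at most $4n^2$ of them.

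Finally, let $X,Y$ be subspaces of $W$, with orthogonal projections $P_X,P_Y$. Let $h(a,b)=(Ma,b)$ be a bilinear form. The Hermitian form $a\mapsto\|h(a,\cdot)|_Y\|^2$ on $X$ is given by the operator
\begin{equation}\label{sing}
P_XM^\dagger P_Y^{\sf T}MP_X .
\end{equation}
Its eigenspaces in $X$ are the {\em singular subspaces} of $h|_{X\times Y}$ in $X$. The kernel of $h|_{X\times Y}$ in $X$, if nonzero, is one of them.

\section{Adding generic vectors}

\head{Theorem 1}
{\it There are $m=O(\log n)$ and $D=2^{O(\log^2n)}$, depending only on $n$ and $d$, with the following property. For each finite set $S=S^*$ of tensors of order at most $d$ there is a nonzero real polynomial $g$ on $V^m$, of degree at most $2d^2(2n)^dD$, such that if $g(z)\neq0$, then $T_q^{G_z}$ is spanned by $D$-forests over $S(z)$, for every $q$.}

\pf
We begin with a single trilinear form.

\cl{1}
{\it Let $f$ be a trilinear form on $A\times B\times C$, where $A,B,C$ are subspaces of $W$ with $\dim B\leq\dim A\leq\dim C$. Then each $\gamma$ in some dense open subset of $C$ has the following property. Let $E\subseteq B$ be a singular subspace of $f(\cdot,\cdot,\gamma)$ with $\dim E\geq2$ and $\dim E>\frac34\dim B$. Let $\beta_0\in E$ maximize the rank $r$ of $f(\cdot,\beta_0,\cdot)$, and let $K\subseteq A$ and $K'\subseteq C$ be the two kernels of this form. Then $r<\frac34\dim A$, and $f$ vanishes on $K\times E\times K'$.}

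\pfcl
For $\beta\in B$ and $\gamma\in C$ define linear maps $M_\gamma$ on $B$ and $N_\beta$ on $C$, with values in the dual space of $A$, by
\begin{equation}
M_\gamma\beta=N_\beta\gamma:=f(\cdot,\beta,\gamma).
\end{equation}
The singular subspaces in $B$ are the eigenspaces of $H:=M_\gamma^\dagger M_\gamma$. The number of distinct eigenvalues of $H$ is the rank of the matrix $(\tr H^{i+j})_{i,j\geq0}$. So it is maximal on a dense open set. Take $\gamma$ in this set. Near $\gamma$ the multiplicities are constant, and the eigenvalues and eigenprojections are smooth functions. Let $\lambda$ and $\Pi$ be those belonging to $E$.

For $\eta\in C$, let a dot denote the derivative at $t=0$ along $\gamma+t\eta$, with $t$ real. Differentiating $H\Pi=\lambda\Pi$ and multiplying by $\Pi$ on the left gives
\begin{equation}
\Pi(M_\gamma^\dagger M_\eta+M_\eta^\dagger M_\gamma)\Pi=\dot\lambda\Pi .
\end{equation}
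Together with the same equation for $i\eta$, this shows that $\Pi M_\gamma^\dagger M_\eta\Pi$ is a multiple of $\Pi$. So for orthogonal $\beta,\beta'\in E$ we have $0=\langle M_\eta\beta',M_\gamma\beta\rangle=\langle N_{\beta'}\eta,N_\beta\gamma\rangle$. As $\eta$ is arbitrary,
\begin{equation}\label{orth}
N_{\beta'}^\dagger N_\beta\gamma=0 .
\end{equation}
This also holds at each point near $\gamma$, for orthogonal vectors in the corresponding eigenspace.

Fix nonzero orthogonal $\beta,\beta'\in E$, and consider the curves $\Pi\beta$ and $\Pi\beta'$ along $\gamma+t\eta$. As $\Pi\dot\Pi\Pi=0$, their derivatives $\dot\Pi\beta$ and $\dot\Pi\beta'$ lie in $B\cap E^\perp$. So their inner product is $O(t^2)$, and a correction of order $t^2$ within the eigenspace makes them orthogonal. Differentiating (\ref{orth}) now gives
\begin{equation}
N_{\beta'}^\dagger N_\beta\eta=-N_{\dot\Pi\beta'}^\dagger N_\beta\gamma-N_{\beta'}^\dagger N_{\dot\Pi\beta}\gamma .
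\end{equation}
Put $\delta:=\dim B-\dim E$. Each term on the right lies in a subspace of dimension at most $\delta$ that does not depend on $\eta$. Hence $\rank(N_{\beta'}^\dagger N_\beta)\leq2\delta$. By Sylvester's rank inequality,
\begin{equation}
\rank N_\beta+\rank N_{\beta'}\leq\dim A+2\delta<\tfrac32\dim A .
\end{equation}
After applying a generic unitary transformation of $E$ to the pair $\beta,\beta'$, both ranks equal $r$. So $r<\frac34\dim A$.

Suppose $f(a,\beta,c)\neq0$ with $a\in K$, $\beta\in E$, $c\in K'$. Border a nonsingular $r\times r$ block of $f(\cdot,\beta_0,\cdot)$ by $a$ and $c$. The corresponding minor of $f(\cdot,\beta_0+t\beta,\cdot)$ has a nonzero linear term in $t$. This contradicts the maximality of $r$.
\obx

Let $R$ be the least even integer with $(\frac34)^{R/2}(2n)^3\leq1$. So $R=O(\log n)$.

\cl{2}
{\it Let $F=F^*$ be a finite set of tensors of order $3$. For $y\in W^{R+1}$ let $L$ be the span of the trees over $F(y)$ with one leg and size at most $3(4n^2)^R$. Then, for a dense set of $y$, each $f\in F$ vanishes on $L^\perp\times L^\perp\times L^\perp$.}

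\pfcl
We may assume that $F$ is closed under permuting arguments. We choose $y_1,y_2,\ldots$ one at a time, each from a dense set that depends on the earlier choices.

Let $\EE_0$ consist of the scalar operators. Let $\EE_r$ be the smallest algebra of operators on $W$ that is closed under adjoints and transposes and that contains $\EE_{r-1}$ and all operators $f(\cdot,\cdot,a)$ with $f\in F$ and $a\in\EE_{r-1}y_r$. Then $\EE_r$ lies in the span of the trees of size at most $s_r$, where $s_0=0$ and $s_r=4n^2(s_{r-1}+2)$. By induction, $s_r+3\leq3(4n^2)^r$.

Choose orthogonal decompositions $\PP_0,\PP_1,\ldots$ of $W$, each refining the previous one, such that the members of $\PP_r$ are ranges of minimal projections of $\EE_r$. Then:
\begin{equation}\label{big}
\parbox{11cm}{if $P_X\in\EE_r$, and $X'\in\PP_r$ satisfies $X'\subseteq X$ and $\dim X'>\frac12\dim X$, then $X'$ lies in an eigenspace of each Hermitian $h\in P_X\EE_rP_X$.}
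\end{equation}
Indeed, by minimality $P_{X'}\EE_rP_{X'}=\C P_{X'}$. So each element of $\EE_r$ is either zero or injective on $X'$. The element $(P_X-P_{X'})h$ maps $X'$ to a space of smaller dimension, and hence it vanishes on $X'$. So $h$ preserves $X'$, and it acts on $X'$ as a scalar.

Now we specify the choices. Consider any $f\in F$ and any $A,B,C\in\PP_r$ with $\dim B\leq\dim A\leq\dim C$. We require that $\gamma:=P_Cy_{r+1}$ lie in the dense open set of Claim 1. By (\ref{sing}), each singular subspace $E\subseteq B$ of $f(\cdot,\cdot,\gamma)|_{A\times B}$ has $P_E\in\EE_{r+1}$. For each such $E$ we require that $\beta_0:=P_Ey_{r+2}$ maximize, within $E$, the rank of $f(\cdot,\beta_0,\cdot)|_{A\times C}$. So each $y_r$ is subject to finitely many dense open conditions.

Call a triple of members of $\PP_r$ {\em live} if all three have dimension at least 2 and some $f\in F$ is nonzero on their product. Let $(A'',B'',C'')$ be a live triple of $\PP_{r+2}$, and let $(A,B,C)$ be the triple of $\PP_r$ containing it, which is also live. We show:
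\begin{equation}\label{shrink}
\dim A''\dim B''\dim C''\leq\tfrac34\dim A\dim B\dim C .
\end{equation}
If not, each of $A'',B'',C''$ has more than $\frac34$ of the dimension of $A,B,C$, respectively. We can assume $\dim B\leq\dim A\leq\dim C$. Let $f\in F$ be nonzero on $A''\times B''\times C''$, and let $\gamma=P_Cy_{r+1}$. By (\ref{big}), the member of $\PP_{r+1}$ containing $B''$ lies in a singular subspace $E$ of $f(\cdot,\cdot,\gamma)|_{A\times B}$. So Claim 1 applies, with $\beta_0=P_Ey_{r+2}$. It gives $\dim K>\frac14\dim A$ and $\dim K'>\frac14\dim C$. By (\ref{big}), applied to $\EE_{r+2}$, the space $A''$ lies in a singular subspace of $f(\cdot,\beta_0,\cdot)|_{A\times C}$. It meets $K$ nontrivially, so $A''\subseteq K$. Similarly $C''\subseteq K'$. Hence $f$ vanishes on $A''\times B''\times C''$. This contradiction proves (\ref{shrink}).

By (\ref{shrink}) and the choice of $R$, the decomposition $\PP_R$ has no live triple. So each $f\in F$ vanishes on $Y\times Y\times Y$, where $Y$ is the sum of the members of $\PP_R$ of dimension at least 2. Choose $y_{R+1}$ with a nonzero projection on each member of $\PP_R$. Then the one-dimensional members lie in $\EE_Ry_{R+1}\subseteq L$. Hence $L^\perp\subseteq Y$.
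\obx

Put $D_1:=3d(4n^2)^R+1$. The next claim lowers the order by one.

\cl{3}
{\it Let $3\leq e\leq d$, and let $S=S^*$ be a finite set of tensors of order at most $e$. For $z\in W^{R+e-2}$ let $S'$ be the set of trees over $S(z)$ with at most $e-1$ legs and size at most $D_1$. Then $\UU(n)^{S'}=\UU(n)^{S(z)}$ for a dense set of $z$.}

\pfcl
The inclusion $\supseteq$ is clear. Write $z=(w,y)$ with $w\in W^{e-3}$ and $y\in W^{R+1}$. Let $L(z)$ be the span of the trees over $S(z)$ with one leg and size less than $D_1$. Let $Q(z)$ be the orthogonal projection on $L(z)^\perp$. It is smooth on the dense open set $\Omega$ where $\dim L(z)$ is maximal.

For fixed $w$, apply Claim 2 to the tensors $x(w_1,\ldots,w_{e-3},\cdot,\cdot,\cdot)$, with $x\in S$ of order $e$, and their images under $*$. These are trees of size $e-2$. It follows that
\begin{equation}\label{id}
x(w_1,\ldots,w_{e-3},Q(z)a,Q(z)b,Q(z)c)=0\qquad(a,b,c\in W)
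\end{equation}
for a dense set of $z$. By continuity, (\ref{id}) holds on all of $\Omega$.

Fix $z\in\Omega$ and $U\in\UU(n)^{S'}$. Then $U$ fixes all elements of $S(z)$ of order less than $e$. Let $x\in S$ have order $e$, and define
\begin{equation}
x'(a_1,\ldots,a_e):=x(a_1,\ldots,a_e)-x(Ua_1,\ldots,Ua_e).
\end{equation}
We must show that $x'=0$. Note that $U$ fixes each $\ell\in L(z)$, and that it fixes the tensor obtained by inserting $\ell$ in any one argument of $x$. So
\begin{equation}\label{van}
\text{$x'$ vanishes whenever one of its arguments lies in $L(z)$.}
\end{equation}

For $v\in W^{e-3}$ write $z+v:=(w+v,y)$. Choose trees $\ell_1,\ldots,\ell_k$ that form a basis of $L$ at $z$, and hence near $z$. The Taylor coefficients of order $j$ of $\ell_i(z+v)$ are sums of trees with $j+1$ legs, obtained by deleting $j$ leaves. For $j\leq e-3$ these are fixed by $U$. So $\ell_i(z+Uv)=U\ell_i(z+v)+O(|v|^{e-2})$. Since $Q$ is a smooth equivariant function of the basis,
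\begin{equation}
Q(z+Uv)U=UQ(z+v)+O(|v|^{e-2}).
\end{equation}
Apply (\ref{id}) at $z+v$ to $a,b,c$, and at $z+Uv$ to $Ua,Ub,Uc$, and subtract. As $Uw=w$, we get
\begin{equation}
x'(w_1+v_1,\ldots,w_{e-3}+v_{e-3},Q(z+v)a,Q(z+v)b,Q(z+v)c)=O(|v|^{e-2}).
\end{equation}
By (\ref{van}) we can delete the $w_j$. The term of degree $e-3$ in $v$ then gives
\begin{equation}
x'(v_1,\ldots,v_{e-3},Q(z)a,Q(z)b,Q(z)c)=0 .
\end{equation}
(If $e=3$, there is no $v$ and there are no error terms.) By (\ref{van}) we can also delete $Q(z)$. So $x'=0$.
\obx

Apply Claim 3 for $e=d,d-1,\ldots,3$, each time to the set $S'$ just obtained and with new vectors. This uses $m=O(\log n)$ vectors of $V$ in total. Substituting trees for the vertices of a tree gives a tree. So, for $z$ in a dense subset $Z$ of $V^m$, the group $G_z$ is the stabilizer of a $*$-closed set of trees over $S(z)$, each with at most two legs and of size at most $D_1^{d-2}$.

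By (\ref{sch}), the networks over this set span each $T_q^{G_z}$. A component of such a network is a scalar, a product of operators, or a product of operators applied to a vector. Products of at most $4n^2$ operators suffice. So for $z\in Z$, each $T_q^{G_z}$ is spanned by $D$-forests, where $D:=(4n^2+1)D_1^{d-2}=2^{O(\log^2n)}$.

It remains to find $g$. For each $q\leq d$ choose $D$-forests $b_1,\ldots,b_k$ with $q$ legs that are linearly independent at some $z$, with $k$ as large as possible. Let $g$ be the product over $q$ of their Gram determinants. As $k\leq(2n)^q$, its degree is at most $2d^2(2n)^dD$. Let $t$ be any tree with $q\leq d$ legs. The Gram determinant of $b_1,\ldots,b_k,t$ vanishes on $Z$, and hence everywhere. So if $g(z)\neq0$, the span of the $D$-forests contains all trees with at most $d$ legs. By (\ref{con}) it is then closed under contraction, and so it contains all networks over $S(z)$. Now (\ref{sch}) completes the proof.
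\bx

\section{The size of the networks}

\head{Theorem 2}
{\it Let $S=S^*$ be a set of tensors of order at most $d$, and let $G=\UU(n)^S$. Then $T_q^G$ is spanned by the networks over $S$ with $q$ legs and of size at most $(q+2)^{O(n\log^3n)}$.}

\pf
We can assume that $S$ is finite, by passing to a subset with the same span. Take $m$ and $D$ from Theorem 1, and put $\nu:=2mn$. Let $p=(p_1,\ldots,p_s)$ list the closed networks over $S(z)$ of size at most $2dD$ that have no vertexless loop. We view them as polynomials in the $\nu$ real coordinates of $z$. Let $\mathbb{F}:=\C(p_1,\ldots,p_s)$.

\cl{1}
{\it Every closed network over $S(z)$ belongs to $\mathbb{F}$.}

\pfcl
Consider the $\mathbb{F}$-linear span of the $D$-forests, viewed as functions of $z$. Let $t$ be a tree with at most $d$ legs and size at most $2D$. For generic $z$, it is a linear combination of the $D$-forests $b_1,\ldots,b_k$ chosen at the end of Section 3. The inner products $\langle t,b_j\rangle$ and $\langle b_i,b_j\rangle$ belong to $\mathbb{F}$. So the coefficients belong to $\mathbb{F}$, by Cramer's rule. Hence the span contains all such trees, and in particular $S(z)$. By (\ref{con}) it is closed under contraction. So it contains all networks. Its part of order 0 is $\mathbb{F}$.
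\obx

The next claim is classical elimination theory, due to Kronecker and Perron. We include a proof.

\cl{2}
{\it Let $\varphi\in\mathbb{F}$ be a polynomial in $z$, and let $\varphi$ and all $p_i$ have degree at most $\Delta$. Then there are polynomials $P,P'$ of degree at most $J:=(\nu+2)(\Delta+1)^{\nu+1}$ with $P'(p)\neq0$ and $\varphi P'(p)=P(p)$.}

\pfcl
Let $\bar p=(p_1,\ldots,p_r)$ be a transcendence basis of $\mathbb{F}$, so $r\leq\nu$. Let $\theta$ be a linear combination of the $p_i$ that generates $\mathbb{F}$ over $\C(\bar p)$, and let $u$ be a new variable. Let $M(Y,u,X)$ be the irreducible polynomial with
\begin{equation}\label{min}
M(\bar p,u,\theta+u\varphi)=0 .
\end{equation}
Then $M(\bar p,u,X)=c(\bar p)\prod_\sigma(X-\sigma\theta-u\,\sigma\varphi)$ for some nonzero polynomial $c$. Here $\sigma$ runs over the embeddings of $\mathbb{F}$ in an algebraic closure of $\C(\bar p)$. The $\sigma\theta$ are distinct, so $\partial_XM(\bar p,0,\theta)\neq0$. Differentiating (\ref{min}) at $u=0$ gives
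\begin{equation}
\varphi\cdot\partial_XM(\bar p,0,\theta)=-\partial_uM(\bar p,0,\theta).
\end{equation}

It remains to bound the degree of $M$. Restrict $z$ to an $r$-dimensional affine subspace on which $p_1,\ldots,p_r$ stay algebraically independent. The relations between $\bar p,u,\theta+u\varphi$ there form a prime ideal of height one containing $M$, so they are the multiples of $M$. These $r+2$ polynomials in $r+1$ variables have degree at most $\Delta+1$. For $j:=(r+2)(\Delta+1)^{r+1}$ we have
\begin{equation}
\binom{j+r+2}{r+2}>(\Delta+1)^{r+1}\binom{j+r+1}{r+1}\geq\binom{j(\Delta+1)+r+1}{r+1}.
\end{equation}
So there is a nonzero relation of degree at most $j$. Hence $\deg M\leq j\leq J$.
\obx

Take $\Delta:=(q+2)dD$ and $N:=4dDJ+qD$. As $\nu=O(n\log n)$ and $\log D=O(\log^2n)$, we have $N\leq(q+2)^{O(n\log^3n)}$. Let $t\in T_q^G$ be orthogonal to all networks over $S$ of size at most $N$. It suffices to show that $t=0$.

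Let $b$ be a $D$-forest over $S(z)$ with $q$ legs, and put $\varphi(z):=\langle b(z),t\rangle$. This polynomial has degree at most $qD$. By (\ref{sch}), it is a linear combination of closed networks over $S(z)$. So $\varphi\in\mathbb{F}$ by Claim 1. Take $P$ and $P'$ from Claim 2. Then
\begin{equation}
P'(p)\,\overline{P(p)}\;b
\end{equation}
is a linear combination of networks over $S(z)$ of size at most $N$.

Integrate it over the standard Gaussian measure $\mu$ on $V^m$. By Wick's formula, the integral of a network is the sum over all ways of pairing, for each $i$, the vertices $z_i$ with the vertices $z_i^*$, each pair being replaced by $I$. So the integral is a linear combination of networks over $S$ of size at most $N$, and it is orthogonal to $t$. Therefore
\begin{equation}
0=\int P'(p)\,\overline{P(p)}\,\varphi\,d\mu=\int|P(p)|^2\,d\mu .
\end{equation}
So $P(p)=0$, and hence $\varphi=0$.

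Thus $t$ is orthogonal to all $D$-forests over $S(z)$, for every $z$. If $g(z)\neq0$, these forests span $T_q^{G_z}$, which contains $t$. So $t=0$.
\bx

\section{Corollaries}

Let $x=(x_1,\ldots,x_k)$ and $y=(y_1,\ldots,y_k)$ be tuples of tensors of order at most $d$, where $x_i$ and $y_i$ have the same type. Call them {\em unitarily equivalent} if some $U\in\UU(n)$ satisfies $x_i^U=y_i$ for all $i$. A network whose vertices are labelled by symbols $1,\ldots,k,1^*,\ldots,k^*$ can be evaluated at $x$ and at $y$. If it is closed and has size $j$, it is a $\UU(n)$-invariant polynomial of degree $j$ in the entries and their conjugates.

\head{Corollary 2.1}
{\it There is an $N=2^{O(n\log^3n)}$, independent of $k$, such that $x$ and $y$ are unitarily equivalent if each closed network of size at most $N$ has the same value at $x$ and at $y$. So the invariant polynomials of degree at most $N$ separate the unitary orbits.}

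\pf
We work over $V\oplus V$. Let $P_1,P_2$ be the projections on the two summands, and put $E:=P_1\otimes P_1+P_2\otimes P_2$. Let $S$ consist of $E$, the tensors $x_i\oplus y_i$, and their images under $*$. Let $G$ be the stabilizer of $S$ in $\UU(2n)$.

Each $U\in G$ fixes $E$. So conjugation by $U$ preserves the algebra spanned by $P_1$ and $P_2$, and hence it fixes or interchanges them. If some $U\in G$ interchanges them, then $x$ and $y$ are unitarily equivalent. So assume that $G$ fixes $P_1$. By Theorem 2 (for order $\max\{d,4\}$), $P_1$ is a linear combination of networks $\Gamma$ over $S$ of size at most $N=2^{O(n\log^3n)}$.

Consider the closed networks $\tr(P_1\Gamma)$ and $\tr(P_2\Gamma)$. A nonzero term in their expansion uses a single summand of $V\oplus V$ on each connected component. The component containing $P_1$, respectively $P_2$, therefore contributes the value at $x$, respectively at $y$, of one and the same closed network of size at most $N$. The other components are identical. So $\tr(P_1\Gamma)=\tr(P_2\Gamma)$ for each $\Gamma$. Hence $n=\tr(P_1P_1)=\tr(P_2P_1)=0$, a contradiction.
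\bx

The bound is best possible, up to the factor $\log^3n$ in the exponent. We give a torus example of the kind used in [1] and [6].

\head{Proposition}
{\it For $d=3$, Corollary 2.1 fails if $N<2^{n-1}$.}

\pf
Consider the two tuples
\begin{equation}
\Big(\ \sum_{i=1}^{n-1}e_{i+1}\otimes e_i^*\otimes e_i^*,\quad\sum_{i=1}^n i\,e_i\otimes e_i^*,\quad e_1,\quad\pm e_n\Big).
\end{equation}
A matrix that fixes the second tensor is diagonal. If it also fixes the first and the third, it is the identity. So the tuples are not unitarily equivalent.

In a closed network, let $\alpha$ be the number of vertices labelled $3$ minus the number labelled $3^*$. Define $\beta$ similarly for the label $4$. The matrices ${\rm diag}(u,u^2,u^4,\ldots,u^{2^{n-1}})$ with $|u|=1$ fix the first two tensors. So the value of the network is 0 unless $\alpha+2^{n-1}\beta=0$. If the size is less than $2^{n-1}$, this equation forces $\beta=0$. Then the value does not depend on the sign.
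\bx

By the First Fundamental Theorem for ${\rm GL}(n,\C)$, each invariant polynomial of degree $j$ is a linear combination of closed networks of size at most $j$. So no invariant of degree less than $2^{n-1}$ separates these two orbits.

\section{Deciding unitary equivalence}

We use the following theorem of Renegar [14]. Given a polynomial of degree $\Delta\geq2$ in $\nu$ variables, with integer coefficients of at most $\tau$ bits, one can decide in $\tau^{O(1)}\Delta^{O(\nu)}$ bit operations whether it has a real zero.

\head{Theorem 3}
{\it Let $x$ and $y$ be tuples of tensors of order at most $d$, with entries in $\mathbb{Q}(i)$ and of total bit size $\Lambda$. One can decide whether they are unitarily equivalent in deterministic time $\Lambda^{O(1)}2^{O(n\log^3n)}$.}

\pf
Take $m$, $D$ and $g$ from Theorem 1, applied to the set of all $x_i$ and $x_i^*$. Put $\nu:=2mn$. We consider labelled networks with additional labels for $z_1,\ldots,z_m$ and their images under $*$. Let $\MM$ consist of the $D$-forests with at most $d$ legs, and of the trees with at most $d$ legs and size at most $2D$. Say that $z'\in V^m$ {\em matches} $z\in V^m$ if
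\begin{equation}\label{match}
\langle\Gamma(x,z),\Gamma'(x,z)\rangle=\langle\Gamma(y,z'),\Gamma'(y,z')\rangle
\end{equation}
for all $\Gamma,\Gamma'\in\MM$ with the same number of legs. If $y=x^U$, then $Uz$ matches $z$. Conversely:

\cl{1}
{\it If $g(z)\neq0$ and some $z'$ matches $z$, then $x$ and $y$ are unitarily equivalent.}

\pfcl
By (\ref{match}), a linear combination of members of $\MM$ has the same norm at $(x,z)$ and at $(y,z')$. So if it vanishes at $(x,z)$, it vanishes at $(y,z')$. Consider the span of the pairs $(b(x,z),b(y,z'))$, where $b$ is a $D$-forest. By Theorem 1 it contains the pair of values of each tree in $\MM$. By (\ref{con}) and (\ref{match}) it is closed under contraction. So it contains the pair of values of every network. Its part of order 0 is spanned by $(1,1)$. Hence all closed networks have the same value at $x$ and at $y$, and Corollary 2.1 applies.
\obx

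Let $Z$ be the set of $z$ whose real coordinates lie in $\{0,1,\ldots,2d^2(2n)^dD\}$. It has $2^{O(n\log^3n)}$ elements, and $g$ does not vanish on all of it. So $x$ and $y$ are unitarily equivalent if and only if each $z\in Z$ has a match.

Fix $z\in Z$. To each $\Gamma\in\MM$ assign the pair consisting of the tensor $\Gamma(x,z)$ and the polynomial map $z'\mapsto\Gamma(y,z')$. These pairs lie in a space of dimension $D^{O(\nu)}=2^{O(n\log^3n)}$. It suffices to impose (\ref{match}) on a basis of their span, which we compute as follows.

Each tree with at least two vertices and at most $d$ legs can be cut along an edge into two trees with at most $d$ legs each. Indeed, if two vertices carry legs, cut an edge between them. Otherwise, cut an edge at the vertex that carries the legs. So for $j=1,\ldots,2D$ in turn, we can compute a basis for the trees of size at most $j$. We join basis elements of smaller sizes in all possible ways and select a linearly independent subset. Products of at most $d$ basis elements for the trees with at most two legs and size at most $D$, with all orders of the legs, then span the $D$-forests in $\MM$.

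Each basis element is the value of a network of size at most $dD$. So its coefficients have $(\Lambda D)^{O(1)}$ bits, and the computation takes time $\Lambda^{O(1)}D^{O(\nu)}$. Finally, add the squared absolute values of the differences in (\ref{match}), and clear denominators. This gives one polynomial of degree at most $4dD$ in $\nu$ real variables, whose real zeros are the matches of $z$. Renegar's algorithm decides whether it has one, within the stated time.
\bx

\section{Applications to other groups}

Corollary 2.1 and Theorem 3 extend to any subgroup of $\UU(n)$ that is the stabilizer of tensors of bounded order. One adds these tensors to both tuples.

\bigskip\noindent
{\bf The orthogonal group.}
The stabilizer of $\sum_ie_i\otimes e_i$ in $\UU(n)$ is $O(n,\mathbb{R})$. So orthogonal equivalence of real tensors of order at most $d$ can be decided in time $\Lambda^{O(1)}2^{O(n\log^3n)}$. The closed networks are now the partition functions of graphs in a real edge-colouring model with $n$ colours. Young [18] showed that equality of all these partition functions implies orthogonal equivalence. By Corollary 2.1, graphs with $2^{O(n\log^3n)}$ vertices suffice.

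\bigskip\noindent
{\bf Local unitary groups.}
Let $V=V_1\oplus\cdots\oplus V_r$ with $r$ fixed. The stabilizer of the $r$ projections is $\UU(V_1)\times\cdots\times\UU(V_r)$. Pure states on $V_1\otimes\cdots\otimes V_r$ are tensors of order $r$ over $V$, and mixed states are tensors of order $2r$. So local unitary equivalence is detected by invariants of degree $2^{O(n\log^3n)}$, and it can be decided in time $\Lambda^{O(1)}2^{O(n\log^3n)}$. Here $n$ is the sum of the local dimensions.

\bigskip
We do not know whether the factor $\log^3n$ can be removed. Moreover, our proofs use the condition $S=S^*$ in an essential way. They bound the degree of separating invariants for compact groups. They do not bound the degree of generators of the invariant ring, or of the invariants that define the null cone of ${\rm GL}(n,\C)$. For those problems the gap between $2^{\Omega(n)}$ and $2^{O(n^2)}$ remains, as far as we know.

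\section*{References}
{\small
\begin{itemize}
\item[{[1]}] A. Acuaviva, V. Makam, H. Nieuwboer, D. P\'erez-Garc\'{\i}a, F. Sittner, M. Walter, F. Witteveen, The minimal canonical form of a tensor network, {\em Proc.\ FOCS} 2023.
\item[{[2]}] L. Babai, On the order of uniprimitive permutation groups, {\em Annals of Mathematics} 113 (1981) 553--568.
\item[{[3]}] Z. Chen, J.A. Grochow, Y. Qiao, G. Tang, C. Zhang, On the complexity of isomorphism problems for tensors, groups, and polynomials III: actions by classical groups, {\em Proc.\ ITCS} 2024.
\item[{[4]}] A. Cohen, G. Moshkovitz, Partition and analytic rank are equivalent over large fields, {\em Duke Mathematical Journal} 172 (2023).
\item[{[5]}] H. Derksen, Polynomial bounds for rings of invariants, {\em Proceedings of the American Mathematical Society} 129 (2001) 955--963.
\item[{[6]}] H. Derksen, V. Makam, An exponential lower bound for the degrees of invariants of cubic forms and tensor actions, {\em Advances in Mathematics} 368 (2020) 107136.
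\item[{[7]}] H. Derksen, V. Makam, Invariant theory and wheeled PROPs, arXiv:1909.00443.
\item[{[8]}] H. Flanders, On spaces of linear transformations with bounded rank, {\em Journal of the London Mathematical Society} 37 (1962) 10--16.
\item[{[9]}] G. Ivanyos, E. Mendoza, Y. Qiao, X. Sun, C. Zhang, Faster isomorphism testing of $p$-groups of Frattini class 2, {\em Proc.\ FOCS} 2024.
\item[{[10]}] Y. Li, Y. Qiao, Linear algebraic analogues of the graph isomorphism problem and the Erd\H{o}s--R\'enyi model, {\em Proc.\ FOCS} 2017.
\item[{[11]}] V. Lysikov, M. Walter, Complexity theory of orbit closure intersection for tensors: reductions, completeness, and graph isomorphism hardness, arXiv:2411.04639.
\item[{[12]}] C. Pearcy, A complete set of unitary invariants for operators generating finite $W^*$-algebras of type I, {\em Pacific Journal of Mathematics} 12 (1962) 1405--1416.
\item[{[13]}] G. Regts, The rank of edge connection matrices and the dimension of algebras of invariant tensors, arXiv:1106.6197.
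\item[{[14]}] J. Renegar, On the computational complexity and geometry of the first-order theory of the reals, Part I, {\em Journal of Symbolic Computation} 13 (1992) 255--299.
\item[{[15]}] A. Schrijver, Tensor subalgebras and First Fundamental Theorems in invariant theory, {\em Journal of Algebra} 319 (2008) 1305--1319; arXiv:math/0604240.
\item[{[16]}] X. Sun, Faster isomorphism for $p$-groups of class 2 and exponent $p$, {\em Proc.\ STOC} 2023.
\item[{[17]}] J. Turner, J. Morton, A complete set of invariants for LU-equivalence of density operators, {\em SIGMA} 13 (2017) 028.
\item[{[18]}] B. Young, The converse of the real orthogonal Holant theorem, arXiv:2409.06911.
\end{itemize}
}

\end{document}
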